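\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bbC{\mathbb{C}}
\def\bbQ{\mathbb{Q}}
\def\bbR{\mathbb{R}}
\def\bbZ{\mathbb{Z}}
\def\calC{\mathcal{C}}
\def\calF{\mathcal{F}}
\def\calS{\mathcal{S}}
\def\frakS{\mathfrak{S}}

\title{On the skein modules of spherical 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Homflypt and Kauffman skein modules of all closed oriented 3-manifolds with finite fundamental group. They are free over $\bbZ[a^{\pm1},z^{\pm1}]$, with bases indexed by multisets of nontrivial conjugacy classes, taken up to inversion in the Kauffman case. This proves Przytycki's freeness conjecture for these manifolds. The proof uses a family of bases of the cocenter of the Hecke algebra of type $A$.
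\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

At the end of the 1980s, Przytycki \cite{P1} and Turaev \cite{T1} introduced skein modules in order to extend the polynomial invariants of links in $S^3$ to other 3-manifolds. The Homflypt and Kauffman skein modules of a thickened surface are free, see \cite{T1}, \cite{P2}, \cite{Li}. Much less is known for closed manifolds. Przytycki conjectured that the Homflypt skein module of a rational homology sphere without incompressible surfaces is free, and is isomorphic to the symmetric algebra on the set of nontrivial conjugacy classes of the fundamental group, see \cite[Problem 1.92]{Ki}. Our goal is to prove this conjecture, and its analogue for the Kauffman relation, for every manifold with finite fundamental group.

For the projective space both modules were computed by Mroczkowski \cite{M}. Cornwell \cite{C} constructed Homflypt polynomials for links in all lens spaces, and Gabrov\v sek and Mroczkowski \cite{GM} gave a basis of the Homflypt skein module of $L(p,1)$. An approach through braids is surveyed in \cite{D}. These works use diagrams which are specific to lens spaces. To our knowledge, the Homflypt skein module was not known for any manifold with non-cyclic finite fundamental group, e.g., for the Poincar\'e sphere, and the Kauffman skein module was not known for any spherical manifold other than $S^3$ and $\bbR P^3$.

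Another motivation comes from the work of Kalfagianni and Lin \cite{KL}, \cite{Ka}. For a large class of rational homology spheres they constructed link invariants which satisfy the skein relations, and take prescribed values on one link in each homotopy class. These invariants are formal power series. It is natural to ask whether the initial links can be chosen so that the series are Laurent polynomials. The difficulty is to show that the process of resolving a link by skein relations terminates. We obtain termination from the length of links in the round metric.

\smallskip

Let us now state the results and explain how the paper is organized. Set $R=\bbZ[a^{\pm1},z^{\pm1}]$. Let $M$ be a closed connected oriented 3-manifold with finite fundamental group $\Gamma$. By Perelman's theorem, see \cite{MoT}, we have $M=\Gamma\backslash S^3$, where $\Gamma\subset SO(4)$ acts freely. For $\gamma\neq1$ let $\theta(\gamma)$ be the length of a shortest loop in the class of $\gamma$.

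\medskip

{\bf Theorem 1.} {\sl The following hold.

$(a)$ The Homflypt skein module of $M$ is a free $R$-module. It has a basis of links $L_\Lambda$, where $\Lambda$ runs over the finite multisets of nontrivial conjugacy classes of $\Gamma$ and the components of $L_\Lambda$ represent the elements of $\Lambda$.

$(b)$ The same holds for the Kauffman skein module, each conjugacy class being identified with its inverse.

$(c)$ In both cases, a link of length at most $\ell$ is a linear combination of the $L_\Lambda$ such that $\sum_{\gamma\in\Lambda}\theta(\gamma)\leqslant\ell$.}

\medskip

For the Poincar\'e sphere, both bases are indexed by the monomials in 8 variables. For $L(p,q)$, the basis of the Kauffman skein module is indexed by the monomials in $\lfloor p/2\rfloor$ variables.

In Section 2 we prove that tangles made of straight segments form a basis of the skein module of a ball, and that expanding in this basis does not increase length. In Section 3 we combine this with Birkhoff's curve shortening \cite{B} to reduce to closed braids around closed geodesics. On a sphere most closed geodesics are unstable, and the others may come in families. So we need a basis of the skein module of closed braids, i.e., of the cocenter of the Hecke algebra, which is adapted to the second variation of length. It is constructed in Section 4. We view a closed braid as a map $u:\bbR\to\bbC^d$ such that $u(t+p)=\zeta\,w\,u(t)$, where $w$ is a permutation and $\zeta$ is the holonomy along the geodesic.

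\medskip

{\bf Theorem 2.} {\sl Fix $d\geqslant2$, $p>0$ and $\zeta\in\bbC$ with $|\zeta|=1$. The cocenter of the Hecke algebra of $\frakS_d$ has an $R$-basis of closed braids $B_\lambda$, indexed by the partitions of $d$, such that

$(a)$ the permutation $w$ of $B_\lambda$ has cycle type $\lambda$,

$(b)$ there are braids isotopic to $B_\lambda$ which converge to a nonzero eigenfunction of $-d^2/dt^2$ for its least eigenvalue on the maps $u$ as above with $\sum_iu_i=0$.}

\medskip

The use of eigenvectors of $w$ to select representatives of conjugacy classes comes from He and Nie's proof \cite{HN} of the theorem of Geck and Pfeiffer \cite{GP}. In Section 5 we deduce that the links $L_\Lambda$ span the skein module. Their linear independence is due to Kalfagianni and Lin \cite{KL}, \cite{Ka}. Their argument is short when $\Gamma$ is finite, and we give it in the appendix.

\section{Generalities}

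\subsection{Skein modules}

We treat two cases together. In case (H) links are framed and oriented, and in case (K) they are framed and unoriented. Links are piecewise smooth, and the empty link is allowed. The skein module $\calS(M)$ is the $R$-module generated by the isotopy classes of links, with the relations
\begin{equation}\label{skein}
\begin{gathered}
L_+-L_-=\begin{cases}zL_0&\text{in case (H)},\\ z(L_0-L_\infty)&\text{in case (K)},\end{cases}\\
L^{(1)}=aL,\qquad L\sqcup O=\delta L.
\end{gathered}
\end{equation}
Here $L^{(1)}$ is $L$ with a positive twist added to the framing, and $O$ is the trivially framed unknot in a ball. We have $\delta=(a-a^{-1})/z$ in case (H) and $\delta=1+(a-a^{-1})/z$ in case (K). Whether a link belongs to a given submodule does not depend on its framing.

A \emph{singular link} is an immersed link with exactly one double point, at which the tangent lines are distinct. It has two resolutions $L_\pm$, and one or two \emph{smoothings} $L_0$, $L_\infty$. A smoothing is obtained by pulling apart two arcs which have a corner at the double point. Its \emph{angle} is the angle by which the tangent vector turns at these corners.

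\begin{remark}
Since $M$ is a rational homology sphere, a framed oriented link $L$ has a rational linking number $n(L)$ with its parallel copy. Its class modulo $\bbZ$ depends only on the homology class of $L$. Multiplying $L$ by $a^{-\lfloor n(L)\rfloor}$ identifies $\calS(M)$, in case (H), with the module of unframed links with the relation $aL_+-a^{-1}L_-=zL_0$.
\end{remark}

\subsection{Tangles in a ball}

Let $B\subset\bbR^3$ be a round ball and let $X\subset\partial B$ be a finite set of even cardinality. In case (H), half of the points are inputs and the others are outputs. Let $\calS(B,X)$ be the skein module of tangles with boundary $X$. Let $\Pi$ be the set of pairings of $X$, each input being paired with an output in case (H).

A tangle diagram is \emph{reduced} if it has no closed component, no strand crosses itself, and two strands cross at most once. We use the following standard fact, see \cite{T2}, \cite{MT}, \cite{MW}. Choose for each $\pi\in\Pi$ a reduced diagram with the pairing $\pi$, with arbitrary signs at the crossings. Then these diagrams form an $R$-basis of $\calS(B,X)$.

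Let $H$ be a plane disjoint from $X$. Let $n_H(\pi)$ be the number of pairs of $\pi$ which are separated by $H$. Let $\calS_{H,k}$ be the span of the tangles which meet $H$ transversally in at most $k$ points. Both depend only on the connected component of $H$ in the space of planes disjoint from $X$.

\begin{lemma}\label{rank}
The module $\calS_{H,k}$ is generated by $\sharp\{\pi\in\Pi\,;\,n_H(\pi)\leqslant k\}$ elements.
\end{lemma}

\begin{proof}
A tangle meeting $H$ in $k$ points is the composition of two halves, which we expand in reduced diagrams. If a strand of one half has both ends on $H$, we choose it to lie over all other strands. It can then be pushed through $H$, so the tangle lies in $\calS_{H,k-2}$. Otherwise, we choose each half to be the composition of a braid adjacent to $H$ with a diagram which depends only on the induced partial pairing of the points of $X$ on that side. We compose the two braids and expand again in reduced diagrams. Modulo $\calS_{H,k-2}$, one generator remains for each $\pi$ with $n_H(\pi)=k$.
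\end{proof}

\subsection{Straight tangles}

Assume that no four points of $X$ are coplanar. The chords joining the pairs of $\pi$ are disjoint. They form a tangle $T_\pi$, which we frame arbitrarily.

\begin{proposition}\label{straight}
$(a)$ The tangles $T_\pi$ form an $R$-basis of $\calS(B,X)$.

$(b)$ If $T_\pi$ occurs in the expansion of a tangle $T$, then $n_H(\pi)\leqslant\sharp(T\cap H)$ for each plane $H$ disjoint from $X$ and transverse to $T$.
\end{proposition}

\begin{proof}
First, let $X$ be arbitrary, and let $(T'_\pi)$ be any basis such that $T'_\pi\in\calS_{H,n_H(\pi)}$ for all $H$, $\pi$. Then
\begin{equation}\label{adapted}
\calS_{H,k}=\bigoplus_{n_H(\pi)\leqslant k}R\,T'_\pi.
\end{equation}
Indeed, the right hand side is contained in the left hand side. The quotient is torsion by Lemma \ref{rank} and embeds in a free module, so it is zero. In particular $(a)$ implies $(b)$.

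If $X$ is close to a circle, then the $T_\pi$ project to reduced diagrams in the plane of the circle, and $(a)$ holds. We join any other $X$ to such a set by a generic path, and we identify the skein modules along it by an isotopy of $B$. The $T_\pi$ move by isotopies, except at finitely many times where exactly one quadruple of points is coplanar. At such a time the two diagonals of this quadruple meet. Let $(T^-_\pi)$ and $(T^+_\pi)$ be the families just before and just after, viewed in $\calS(B,X)$ for the set $X$ at that time. Assume that the first one is a basis. Then it satisfies \eqref{adapted}.

If $\pi$ does not contain both diagonals, then $T^+_\pi=T^-_\pi$. If it does, then $T^+_\pi-T^-_\pi$ is a combination of smoothings, for a suitable choice of framings. Such a smoothing lies in $\calS_{H,n_H(\pi)}$ for all $H$. It lies in $\calS_{H,n_H(\pi)-2}$ if $H$ passes through the double point and separates the two smoothed arcs. By \eqref{adapted}, it involves only pairings $\pi'$ such that $n_H(\pi')\leqslant n_H(\pi)$ for all $H$, with a strict inequality for some $H$. Thus the transition matrix is unitriangular, and $(T^+_\pi)$ is a basis.
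\end{proof}

Central projection takes a geodesic ball of radius less than $\pi/2$ in $S^3$ to a round ball in $\bbR^3$, geodesics to lines, and great spheres to planes. So the proposition applies to such a ball.

Let $H_d$ be the Hecke algebra of $\frakS_d$, i.e., the quotient of the group algebra over $R$ of the braid group by the relations $\sigma_i-\sigma_i^{-1}=z$. In case (H) it is the module $\calS(B,X)$, with $d$ inputs at the bottom and $d$ outputs at the top.

\begin{corollary}\label{shorter}
$(a)$ In a geodesic ball of $S^3$, the straight tangles which occur in the expansion of $T$ are not longer than $T$.

$(b)$ Let $U:[t_0,t_1]\to\bbC^d$ be a braid with generic endpoints. In $H_d$ it is a linear combination of braids $U_w$ with the same sets of endpoints and with affine strands, which satisfy the inequalities of Proposition \ref{straight}$(b)$ and such that $\int|U_w'|^2\leqslant\int|U'|^2$.
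\end{corollary}

\begin{proof}
By Crofton's formula, the length of a curve in $S^3$ is proportional to its average number of intersections with a great sphere. This proves $(a)$.

For $(b)$, apply the proposition in the ellipsoid $\{(t,x)\,;\,\eta|x|^2+(t-t_0)(t-t_1)\leqslant0\}$, which is an affine image of a ball, and let $\eta$ tend to $0$. For small $\eta$ the straight tangles are isotopic to the braids $U_w$. This gives the expansion and the inequalities for planes. Next, let $K$ bound all speeds. Integrate over the planes $\operatorname{Re}(\bar\xi x)=bt+c$ with $|\xi|=1$, $|b|\leqslant K$, $c\in\bbR$. The strand $U_i$ contributes
$$\iiint|\operatorname{Re}(\bar\xi U_i')-b|\,db\,d\xi\,dt=2\pi K^2(t_1-t_0)+\pi\int|U_i'|^2dt.$$
This gives the last inequality.
\end{proof}

\subsection{Closed braids}\label{ss:braids}

Fix $p>0$ and $\zeta\in\bbC$ with $|\zeta|=1$. Let $V=V(p,\zeta)$ be the open solid torus obtained from $\bbR\times\bbC$ by identifying $(t,x)$ with $(t+p,\zeta x)$. For $w\in\frakS_d$, let $\calF_w$ be the space of continuous, piecewise $C^1$ maps $u:\bbR\to\bbC^d$ such that
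$$u(t+p)=\zeta\,w\,u(t).$$
We call the coordinates of $u$ its \emph{strands}. Their graphs project to closed curves in $V$, one for each cycle of $w$. If the strands never meet, then $u$ is a \emph{closed braid}. Its \emph{type} is the cycle type of $w$. The isotopy classes of closed braids, modulo the relation $L_+-L_-=zL_0$, generate a module $C_d(V)$ which is isomorphic to the cocenter $H_d/[H_d,H_d]$. It is free, and its rank is the number of partitions of $d$, see \cite{T1}, \cite{GP}.

The isotopy class of a closed braid is unchanged if we translate $t$, multiply by a nonzero complex number, or add the same function to all strands. A \emph{limit} of a closed braid is an element of $\calF_w$ which is a $C^1$-limit of closed braids isotopic to it. For instance, any element of $\calF_w$ whose strands are all equal is a limit.

We say that $u$ is \emph{centered} if $\sum_iu_i=0$, and that it is an \emph{eigenfunction} with eigenvalue $\rho$ if $-u''=\rho u$. If $d\geqslant2$, let $\rho(w)$ be the least eigenvalue on the centered maps in $\calF_w$, and let $E_w$ be the space of centered eigenfunctions with this eigenvalue. We also write $\rho(\lambda)$ for $\rho(w)$, where $\lambda$ is the cycle type of $w$.

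\section{Links close to closed geodesics}

Let $\calS_{<\ell}\subset\calS(M)$ be the span of the links of length less than $\ell$.

\subsection{Geodesic cycles}\label{ss:cycles}

Let $C\subset S^3$ be an oriented great circle. Its stabilizer in $\Gamma$ acts freely on it. So it is cyclic, of order $m$ say, and is generated by an element $g$ which translates $C$ by $p=2\pi/m$. In a positive orthonormal frame of $\bbR^4=\bbC^2$ we have $C=\{(e^{it},0)\}$ and $g=\operatorname{diag}(e^{ip},\zeta)$. The immersed circle $c=C/\langle g\rangle$ in $M$ is called a \emph{primitive geodesic}. The map
$$(t,x)\mapsto(e^{it},x)/\sqrt{1+|x|^2}$$
induces an orientation preserving local diffeomorphism $\varphi:V(p,\zeta)\to M$.

If $u\in\calF_w$ is small in the $C^1$-norm, then
\begin{equation}\label{length}
\operatorname{length}\varphi(u)=dp+\frac12\int_0^p\big(|u'|^2-|u|^2\big)dt+O(\|u\|^4).
\end{equation}
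The great circles close to $C$ are exactly the images of the graphs of the small solutions of $-x''=x$.

A \emph{geodesic cycle} is a finite formal sum $f=\sum_sd_sc_s$ of distinct primitive geodesics, with integers $d_s>0$. In case (K) the $c_s$ must be distinct as unoriented curves, and their orientations are an auxiliary choice. We write $g_s$, $p_s$, $V_s$, $\varphi_s$ for the data attached to $c_s$. The length of $f$ is $\sum_sd_sp_s$. A link, or a singular link, is \emph{$\varepsilon$-close} to $f$ if it is equal to $\bigcup_s\varphi_s(v_s)$, where $v_s$ is a map with $d_s$ strands in $V_s$ whose $C^1$-norm is less than $\varepsilon$.

\subsection{Minimizing sequences}

\begin{proposition}\label{minimize}
Let $N$ be a proper submodule of $\calS(M)$, and let $\ell$ be the infimum of the lengths of the links which are not in $N$. There is a geodesic cycle $f$ of length $\ell$ such that, for each $\varepsilon>0$, some link $\varepsilon$-close to $f$ is not in $N$.
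\end{proposition}

\begin{proof}
We say that a link is \emph{bad} if it is not in $N$. If we expand in straight tangles the part of a bad link which lies in a ball, then at least one of the links which occur is bad.

First, we bound the complexity of a minimizing sequence. Cover $M$ by open balls $B(y_i,r)$, $i=1,\dots,n$, where $2r$ is less than the injectivity radius and less than $\pi/2$. Start with a bad geodesic polygon whose length is close to $\ell$ and less than $\ell+1$. For $i=1,\dots,n$ do the following. By the coarea formula, there is a radius $r_i\in(r,2r)$ such that the boundary of $B(y_i,r_i)$ meets the current link transversally in at most $(\ell+1)/r$ points. Make these points vertices, move them slightly into general position, and replace the tangle in the ball by a straight one so that the link remains bad. By Corollary \ref{shorter}$(a)$, the length increases by an arbitrarily small amount at most. At the end all original vertices have disappeared. So there are bad polygons $L_k$, with at most $n(\ell+1)/r$ vertices, whose lengths tend to $\ell$.

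After extracting a subsequence, the $L_k$ converge edge by edge to a polygon $\Sigma$ of length $\ell$, some edges of which may be points. Choose $\tau$ so small that the balls of radius $2\tau$ around the distinct vertices of $\Sigma$ are disjoint and meet $\Sigma$ only in radii. In the concentric balls of radius $\tau$, replace $L_k$ by straight tangles so that it remains bad. The number of chords in each ball is half the number of radii of $\Sigma$, counted with multiplicities, and each chord has length at most $2\tau$. Since bad links have length at least $\ell$, the length of each chord tends to $2\tau$.

Extracting again, each chord converges to a diameter, which continues the two adjacent edges without an angle. So the new links converge, together with their tangent vectors, to a union of nonconstant closed geodesics of total length $\ell$.
\end{proof}

\subsection{The cabling map}

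Fix a geodesic cycle $f=\sum_sd_sc_s$ of length $\ell$.

\begin{lemma}\label{corner}
For each $\alpha>0$ there is an $\varepsilon>0$ such that any smoothing of angle at least $\alpha$ of a singular link $\varepsilon$-close to $f$ lies in $\calS_{<\ell}$.
\end{lemma}

\begin{proof}
Otherwise, take counterexamples $L_k$ converging to $f$. We may assume that the double points $x_k$ converge to a point $x$, and that the unit tangent vectors before and after one of the corners converge to vectors $e_1\neq e_2$. Fix a ball of radius $\tau$ around $x$ which meets $f$ only in diameters. Let $n$ be their number, counted with multiplicities.

Choose a plane $H$ through $x$, transverse to these diameters, such that $-e_1$ and $e_2$ point to the same side. Choose planes $H_k$ through $x_k$ converging to $H$. The two smoothed arcs lie on opposite sides of $H_k$. Thus, in the ball, the smoothing meets $H_k$ in $n-2$ points. Move the endpoints slightly into general position. By Proposition \ref{straight}$(b)$, each straight tangle in the expansion has a chord which does not meet $H_k$. The length of this chord is bounded away from $2\tau$, because the limits of its endpoints lie strictly on the same side of $H$. The other $n-1$ chords have length at most $2\tau$. Hence all the links in the expansion are shorter than $\ell$ for large $k$, a contradiction.
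\end{proof}

We frame the closed braids in $V_s$ by means of a fixed trivialization of $V_s$.

\begin{proposition}\label{cabling}
$(a)$ There are an $\varepsilon>0$ and a linear map
$$\Psi_f:\bigotimes_sC_{d_s}(V_s)\to\calS(M)/\calS_{<\ell}$$
such that each link $\bigcup_s\varphi_s(v_s)$ which is $\varepsilon$-close to $f$ has the class $\Psi_f(\bigotimes_sv_s)$.

$(b)$ The map $\Psi_f$ does not change if the great circles and their frames move continuously, as long as their stabilizers are constant and the $c_s$ remain distinct.
\end{proposition}

\begin{proof}
The disjoint union of the $c_s$ embeds in the unit tangent bundle of $M$ in case (H), and in the bundle of tangent lines in case (K). By compactness, there is an $\alpha>0$ with the following property, for $\varepsilon$ small. If two branches of $\bigcup_s\varphi_s(v_s)$ meet in $M$ but not in $\bigsqcup_sV_s$, then all the smoothings of this crossing have angle at least $\alpha$. By Lemma \ref{corner}, changing such a crossing does not change the class modulo $\calS_{<\ell}$.

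Two isotopic families of closed braids of norm less than $\varepsilon$ are isotopic through such families, as we see by rescaling. A generic such isotopy projects to a sequence of isotopies and of crossing changes of the kind above. So the class depends only on the isotopy classes of the $v_s$.

The Hecke relation is satisfied. In case (H) it is the skein relation. In case (K) the additional smoothing $L_\infty$ has an angle close to $\pi$, so it lies in $\calS_{<\ell}$ by Lemma \ref{corner}. This proves $(a)$.

The constant $\alpha$ can be chosen uniformly during a small motion as in $(b)$. So this motion also produces only isotopies and crossing changes of the same kind, and $\Psi_f$ is locally constant.
\end{proof}

\section{The cocenter of the Hecke algebra}

In this section we prove Theorem 2, in the following form.

\begin{theorem}\label{cocenter}
For each $V=V(p,\zeta)$ and each $d\geqslant1$, the module $C_d(V)$ has a basis of closed braids $B_\lambda$, one of each type $\lambda$, such that if $d\geqslant2$ then a nonzero element of $E_w$ is a limit of $B_\lambda$. Here $w$ is the permutation of $B_\lambda$.
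\end{theorem}

We use induction on $d$, for all $V$ together. The case $d=1$ is trivial, so let $d\geqslant2$. It is enough to find braids which span $C_d(V)$.

\subsection{Definition of the braids}\label{ss:def}

Let $f\in\calF_w$ be a nonzero centered eigenfunction. The \emph{blocks} of $f$ are the classes of indices for the relation $f_i=f_j$, an equality of functions. There are at least two of them, and $w$ permutes them. Let $s$ run over the orbits of blocks. Suppose that the orbit $s$ consists of $k_s$ blocks of size $d_s$. Note that $d_s<d$.

If $w'$ permutes the blocks in the same way as $w$, then $f\in\calF_{w'}$. A map $v\in\calF_{w'}$ is determined by its restrictions $v_s$ to one block in each orbit. The \emph{cable} $v_s$ is a map with $d_s$ strands in $V_s=V(k_sp,\zeta^{k_s})$, and each family of such maps arises from some $w'$ and $v$. Another choice of block changes $v_s$ by a translation and a rotation.

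Fix $w$ of cycle type $\lambda$. Let $E_w^\circ$ be the set of all $f\in E_w$ such that $f_i=f_j$ only if this equality holds on the whole of $E_w$. It is the complement of finitely many proper complex subspaces, so it is connected. Its elements are nonzero and have the same blocks.

For a generic $f\in E^\circ_w$, strands in different blocks never meet. This is clear if $\rho(w)=0$, because $f$ is constant. If $\rho(w)=\kappa^2>0$, then $E_w$ is the direct sum of its subspaces of frequencies $\pm\kappa$. We have $f_i-f_j=A_+e^{i\kappa t}+A_-e^{-i\kappa t}$, where $A_\pm$ are linear forms on these two subspaces. If they are not both zero, then $|A_+|\neq|A_-|$ generically.

Fix such an $f$. Let $\mu^s$ be the cycle type of $w^{k_s}$ on a block of the orbit $s$. Let $v\in\calF_w$ be a map whose cables are the braids $B_{\mu^s}$ given by the induction hypothesis. We set
\begin{equation}\label{Blambda}
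B_\lambda=f+\varepsilon v,\qquad 0<\varepsilon\ll1.
\end{equation}
This is a closed braid of type $\lambda$ with the limit $f$.

\subsection{Minimizing sequences}

Let $N$ be the span of the $B_\lambda$. Assume that $N\neq C_d(V)$, and call a closed braid bad if it is not in $N$. Let $\rho=\kappa^2$ be the infimum of $\int_0^p|u'|^2/\int_0^p|u|^2$ over all centered bad braids. Set
$$Q(u)=\int_0^p\big(|u'|^2-\rho|u|^2\big)dt.$$
Since centering is an isotopy, we have
\begin{equation}\label{negative}
\text{a centered limit $g$ of a bad braid satisfies $Q(g)\geqslant0$.}
\end{equation}

On an interval $|t-t_0|\leqslant\tau$ with $\kappa\tau<\pi/2$ we use the coordinates
$$\sigma=\kappa^{-1}\tan\kappa(t-t_0),\qquad U=u/\cos\kappa(t-t_0),$$
with $\sigma=t-t_0$ if $\kappa=0$. The solutions of $-u''=\rho u$ become the affine functions, and
\begin{equation}\label{lens}
\int\big(|u'|^2-\rho|u|^2\big)dt=\int|dU/d\sigma|^2d\sigma-\Big[\kappa|u|^2\tan\kappa(t-t_0)\Big].
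\end{equation}
To \emph{straighten} a bad braid over this interval means to apply Corollary \ref{shorter}$(b)$ in these coordinates, after a small perturbation, and to keep a bad term. Up to an arbitrarily small error, this does not increase $Q$. It takes centered braids to centered braids, because the sum of the new strands is affine and vanishes at both ends.

\begin{lemma}\label{local}
$(a)$ There is a nonzero centered eigenfunction with eigenvalue $\rho$ which is a $C^1$-limit of bad braids.

$(b)$ For each nonzero centered eigenfunction $f$ with eigenvalue $\rho$, there is a linear map
$$\Psi_f:\bigotimes_sC_{d_s}(V_s)\to C_d(V)/N$$
such that each closed braid $f+v$ with $v$ small has the class $\Psi_f(\bigotimes_sv_s)$. It is constant along any path of such eigenfunctions with constant blocks.
\end{lemma}

\begin{proof}
We follow Section 3. Take centered bad braids of $L^2$-norm 1 on which $Q$ tends to $0$. A subsequence converges uniformly to a map $u\neq0$ with $Q(u)\leqslant0$. Subdivide $[0,p]$ into intervals as above. By \eqref{lens}, the map $u$ does not vanish at all subdivision points. Straighten the braids over each interval and extract a subsequence. They now converge to a nonzero centered map $f$ which solves $-f''=\rho f$ on each interval and satisfies $Q(f)=0$.

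Let $t_0$ be a subdivision point. Over a short interval $|t-t_0|\leqslant\tau$ the braids split into separate sub-braids, one for each value of the strands of $f$ at $t_0$. Straighten each of them. In the limit, the broken segments of $f$ through a point $(t_0,x)$ are replaced by segments joining the same endpoints. This decreases $Q$ strictly, unless all the new segments pass through $(t_0,x)$. Since $Q\geqslant0$ on centered bad braids, they do. So the new limit has no corner, which proves $(a)$.

Let us prove $(b)$. Distinct solutions have distinct 1-jets at each time. So, for $v$ small, strands of $f+v$ in different blocks can meet only with velocities whose difference is bounded away from $0$. We claim that the smoothing of such a crossing lies in $N$ if $v$ is small enough.

Otherwise, take counterexamples converging to $f$, whose double points converge to $(t_0,x)$. Straighten, over a short interval, the sub-braid formed by the strands which tend to pass through $(t_0,x)$. The plane used in the proof of Lemma \ref{corner} shows that one of the new segments does not pass through $(t_0,x)$ in the limit. So we get bad braids converging to a centered map $g$ with $Q(g)<Q(f)=0$. This contradicts the definition of $\rho$, and proves the claim.

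Thus, changing a crossing between different blocks does not change the class modulo $N$. Part $(b)$ follows as in the proof of Proposition \ref{cabling}.
\end{proof}

\subsection{End of the proof}

By Lemma \ref{local} there is an $f$ such that $\Psi_f\neq0$. Choose one with the largest number of blocks. By the induction hypothesis, there are partitions $\mu^s$ such that
$$b=\Psi_f\Big(\bigotimes_sB_{\mu^s}\Big)\neq0.$$
Let $v\in\calF_w$ have the cables $B_{\mu^s}$. Let $\lambda$ be the cycle type of $w$.

Let $g\in\calF_w$ be a nonzero centered eigenfunction, with eigenvalue $\rho'$, such that $g_s$ is a limit of $v_s$ for each $s$. For small $\varepsilon$, the class $b$ is represented by closed braids arbitrarily close to $f+\varepsilon g$. Since
$$Q(f+\varepsilon g)=\varepsilon^2(\rho'-\rho)\int_0^p|g|^2,$$
the definition of $\rho$ gives $\rho'\geqslant\rho$, as in \eqref{negative}. If $\rho'=\rho$, then $\Psi_{f+\varepsilon g}\neq0$. By the choice of $f$, this forces $g$ to be constant on each block of $f$.

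We apply this remark twice. First, if $d_s\geqslant2$, let $g_s$ be the limit of $B_{\mu^s}$ given by the induction hypothesis, and let the other cables of $g$ be zero. Then $g$ is not constant on the blocks. Hence $\rho(\mu^s)>\rho$.

Next, let $g\in\calF_w$ be any nonzero centered eigenfunction with an eigenvalue $\rho'\leqslant\rho$. Subtracting from each cable $g_s$ the mean of its strands, we get a centered eigenfunction with eigenvalue $\rho'$. It is zero, because $d_s=1$ or $\rho(\mu^s)>\rho$. So $g$ is constant on the blocks. In particular $g_s$ is a limit of $v_s$, and the remark gives $\rho'=\rho$.

We have proved that $\rho(w)=\rho$ and that $f\in E_w^\circ$. Join $f$ in $E_w^\circ$ to the eigenfunction used in \eqref{Blambda}. By Lemma \ref{local}$(b)$, the element $b$ is the class of $B_\lambda$ modulo $N$, which is zero. This contradiction proves Theorem \ref{cocenter}. \qed

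\section{The basis of the skein module}

\subsection{Shortest geodesics}

An element $\gamma\neq1$ of $\Gamma$ has two rotation angles in $(0,\pi]$. The smaller one is $\theta(\gamma)$. We say that $\gamma$ is \emph{isoclinic} if they are equal. Let $Y_\gamma$ be the set of oriented great circles which $\gamma$ translates by $\theta(\gamma)$.

The space of oriented great circles is $S^2\times S^2$. The group $SO(4)$ acts on it by pairs of rotations, and the reversal $y\mapsto\bar y$ is the antipodal map on both factors. There are three cases.
\begin{itemize}
\item If $\gamma$ is not isoclinic, then $Y_\gamma$ is a point.
\item If $\gamma\neq-1$ is isoclinic, then $\gamma$ is a scalar for some orthogonal complex structure, and $Y_\gamma$ is the set of complex lines. It is of the form $S^2\times\{\mathrm{pt}\}$ or $\{\mathrm{pt}\}\times S^2$.
\item If $\gamma=-1$, then $Y_\gamma=S^2\times S^2$.
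\end{itemize}
A primitive geodesic is \emph{exceptional} if the stabilizer of its great circle contains an element $\neq1$ which is not isoclinic. Such an element preserves only two great circles.

In case (H), let $\calC$ be the set of all nontrivial conjugacy classes. In case (K), fix an orientation of each exceptional geodesic. Let $\calC$ contain exactly one class from each set $\{[\gamma],[\gamma^{-1}]\}$ with $\gamma\neq1$. If $\gamma$ is not isoclinic, we take the class whose shortest geodesic follows the fixed orientation. If $\gamma$ is isoclinic, the choice is arbitrary.

\subsection{The links $L_\Lambda$}

Let $\Lambda=(\gamma_1,\dots,\gamma_n)$ be a family of nontrivial elements. The space $Y_\Lambda=\prod_iY_{\gamma_i}$ is a product of 2-spheres. For $h\in\Gamma$ and $i,j\in\{1,\dots,n\}$, possibly equal, consider the locus
\begin{equation}\label{locus}
\{y\in Y_\Lambda\,;\,y_i=hy_j\}.
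\end{equation}
By the description above, it is either $Y_\Lambda$ or a closed submanifold of codimension at least 2, possibly empty. Let $Y_\Lambda^\circ$ be the complement of those loci which are not equal to $Y_\Lambda$. In case (K) we also remove the loci $\{y_i=h\bar y_j\}$ with $i\neq j$.

Assume now that the classes of the $\gamma_i$ are in $\calC$. These last loci have codimension at least 2 if $\gamma_i$ or $\gamma_j$ is isoclinic. Otherwise they are empty, by the choice of $\calC$. So $Y^\circ_\Lambda$ is nonempty and connected.

Let $y\in Y^\circ_\Lambda$. An arc of length $\theta(\gamma_i)$ on $y_i$ projects to a closed geodesic in the class of $\gamma_i$, which is a multiple of a primitive one. The sum of these geodesics is a geodesic cycle $f(y)=\sum_sd_sc_s$ of length $\ell(\Lambda)=\sum_i\theta(\gamma_i)$. The multiplicities of the geodesics which lie on $c_s$ form a partition $\mu^s$ of $d_s$. The stabilizers, and the coincidences between primitive geodesics, are constant on $Y^\circ_\Lambda$. By Proposition \ref{cabling}$(b)$, the element
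\begin{equation}\label{LLambda}
\Psi_{f(y)}\Big(\bigotimes_sB_{\mu^s}\Big)\in\calS(M)/\calS_{<\ell(\Lambda)}
\end{equation}
is independent of $y$, up to a power of $a$ coming from the framings. In the same sense it depends only on the multiset of the classes of the $\gamma_i$.

For each finite multiset $\Lambda$ of elements of $\calC$, we fix $y$ and a link $L_\Lambda=\bigcup_s\varphi_s(v_s)$ representing \eqref{LLambda}, with $v_s$ small and isotopic to $B_{\mu^s}$. Its components represent the elements of $\Lambda$.

\subsection{Proof of Theorem 1}

The links $L_\Lambda$ are linearly independent by Proposition \ref{independent}. So it is enough to prove part $(c)$.

Fix $\ell_0\geqslant0$, and let $N$ be the span of the $L_\Lambda$ with $\ell(\Lambda)\leqslant\ell_0$. Assume that some link of length at most $\ell_0$ is not in $N$. Let $\ell\leqslant\ell_0$ be as in Proposition \ref{minimize}. Then $\calS_{<\ell}\subset N$, so we may view the maps $\Psi_f$, for $f$ of length $\ell$, as maps to $\calS(M)/N$. By Propositions \ref{minimize} and \ref{cabling}, one of them is nonzero. Among the cycles $f=\sum_sd_sc_s$ of length $\ell$ with $\Psi_f\neq0$, choose one for which $\sum_sp_s$ is maximal. This is possible because this sum is at most $\ell$ and is a multiple of $2\pi/\sharp\Gamma$.

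In case (K) we orient the $c_s$ as follows. An exceptional geodesic has its fixed orientation. Any other one is oriented so that $g_s^{d_s}$ is trivial or has its class in $\calC$.

By Theorem \ref{cocenter}, there are partitions $\mu^s$ such that
$$b=\Psi_f\Big(\bigotimes_sB_{\mu^s}\Big)\neq0.$$
Let $w_s$ be the permutation of $B_{\mu^s}$.

\begin{lemma}\label{stable}
Let $u\in\calF_{w_s}$ be a nonzero eigenfunction with an eigenvalue $\rho\leqslant1$. Then $\rho=1$, and all strands of $u$ are equal.
\end{lemma}

\begin{proof}
Assume first that $u$ is a limit of $B_{\mu^s}$. For small $\varepsilon$, the class $b$ is represented by links arbitrarily $C^1$-close to the union of $\varphi_s(\varepsilon u)$ and of the other geodesics of $f$. If $\rho<1$, these links are shorter than $\ell$ by \eqref{length}, so $b=0$. Hence $\rho=1$.

Then this union is a geodesic cycle $f'$ with $\Psi_{f'}\neq0$. Its length is $\ell$, because the lengths of geodesic cycles form a discrete set. The stabilizer of a great circle close to the one over $c_s$ is contained in $\langle g_s\rangle$. So the primitive geodesics underlying $\varphi_s(\varepsilon u)$ have total length $kp_s$, where $k$ is the number of distinct strands of $u$. For small $\varepsilon$ they differ from the other geodesics of $f$. The choice of $f$ implies that $k=1$.

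If $d_s\geqslant2$, we apply this to the limit given by Theorem \ref{cocenter}. It is centered and nonzero, so its strands are not all equal. Hence $\rho(\mu^s)>1$.

Now let $u$ be arbitrary. Subtracting the mean of its strands gives a centered eigenfunction with eigenvalue at most 1, which must be zero. So all strands of $u$ are equal. Thus $u$ is a limit of $B_{\mu^s}$, and the first case applies.
\end{proof}

Let $k$ be a part of $\mu^s$, and set $\gamma=g_s^k$. This element translates the great circle over $c_s$ by $kp_s$. It rotates the orthogonal plane by an angle $\beta\in(-\pi,\pi]$. The function $e^{i\beta t/kp_s}$ defines an eigenfunction in $\calF_{w_s}$ supported on a cycle of length $k$. By Lemma \ref{stable} we have
$$0<kp_s\leqslant|\beta|\leqslant\pi.$$
Thus $\gamma\neq1$, $\theta(\gamma)=kp_s$, and the great circle belongs to $Y_\gamma$. Taking all parts of all the $\mu^s$, we get a family $\Lambda$ of nontrivial elements with $\ell(\Lambda)=\ell$, and a point $y\in Y_\Lambda$.

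We claim that $y\in Y_\Lambda^\circ$. By Section \ref{ss:cycles}, the points of $Y_\Lambda$ near $y$ are given by the families of small eigenfunctions in the spaces $\calF_{w_s}$ with eigenvalue 1. By Lemma \ref{stable}, each of them has equal strands. So each locus \eqref{locus} which contains $y$ contains a neighborhood of $y$, and is equal to $Y_\Lambda$. In case (K), the point $y$ is not on a locus $\{y_i=h\bar y_j\}$, because the $c_s$ are distinct as unoriented curves. This proves the claim.

Next, we check that the classes of $\Lambda$ are in $\calC$ in case (K). If $\gamma_i$ is not isoclinic, its geodesic is exceptional and has the fixed orientation. If $\gamma_i$ is isoclinic, then $Y_{\gamma_i}$ has positive dimension. Since $y\in Y^\circ_\Lambda$, the geodesic $c_s$ which carries $\gamma_i$ carries no other member of $\Lambda$, and it is not exceptional. Hence $\gamma_i=g_s^{d_s}$, and its class is in $\calC$ by our choice of orientation.

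Therefore $f=f(y)$, and $b$ is the class of $L_\Lambda$ modulo $N$, up to a power of $a$. Since $\ell(\Lambda)\leqslant\ell_0$, we get $b=0$. This contradiction finishes the proof. \qed

\appendix

\section{Linear independence}

We follow \cite{KL}, \cite{Ka}. The \emph{homotopy type} of a link is the multiset of the free homotopy classes of its components, which are unoriented in case (K). Set $K=\bbQ[\nu][[h]]$, $a=e^{\nu h}$ and $z=h$. This embeds $R$ in $K[h^{-1}]$, and we have $\delta\in K$.

\begin{proposition}\label{independent}
Let $(L_\Lambda)$ be a family of links with distinct homotopy types and without null-homotopic components. For any elements $x_\Lambda\in K$, there is a link invariant $J$ with values in $K$ which satisfies the relations \eqref{skein} and such that $J(L_\Lambda)=x_\Lambda$. In particular, the $L_\Lambda$ are linearly independent in $\calS(M)$.
\end{proposition}

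\begin{proof}
Assume that $J$ has been constructed modulo $h^n$, with $n\geqslant0$. We must lift it modulo $h^{n+1}$.

Let $m(L)\in\bbQ$ be the sum of the self-linking numbers of the framed components of $L$. Then $a^{-m(L)}J(L)$ is an invariant of unframed links. Lifting it arbitrarily, we get a lift $\tilde J$ which satisfies the framing relation. For a singular link $L_\times$, let $D(L_\times)$ be $hJ(L_0)$ in case (H) and $h(J(L_0)-J(L_\infty))$ in case (K). It is well defined modulo $h^{n+1}$. Set
$$\phi(L_\times)=\tilde J(L_+)-\tilde J(L_-)-D(L_\times)\in h^nK/h^{n+1}K.$$
This element does not depend on the framing. We view it as a jump across the wall of singular links in the space $\mathcal X$ of smooth maps from a fixed disjoint union of circles to $M$.

A generic two-parameter family in $\mathcal X$ meets only two kinds of strata of codimension 2, namely maps with two double points and maps with a cusp. Around a map with two double points the sum of the jumps is zero. Indeed, the values of $\tilde J$ cancel, and
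$$D(L_{\times+})-D(L_{\times-})=D(L_{+\times})-D(L_{-\times}),$$
because both sides are equal to $h^2$ times the same signed sum of values of $J$ on the double smoothings. A cusp bounds a wall of links with a small kink. There $\phi$ vanishes, by the framing relation for $\tilde J$ and the relation $J(L\sqcup O)=\delta J(L)$.

Hence $\phi$ defines a class in $H^1(\mathcal X,h^nK/h^{n+1}K)$. Since $\pi_2(M)=0$, the fundamental group of each component of $\mathcal X$ is a product of centralizers in $\Gamma$. It is finite, so this class is zero. Thus $\phi(L_\times)=\psi(L_+)-\psi(L_-)$ for an invariant $\psi$ of ordered oriented links with values in $h^nK/h^{n+1}K$. We average $\psi$ over the orderings of the components, and over their orientations in case (K). After subtracting it from $\tilde J$, the first two relations in \eqref{skein} hold modulo $h^{n+1}$.

We may still add to $\tilde J$ any function of the homotopy type with values in $h^nK/h^{n+1}K$. The element $\tilde J(L\sqcup O)-\delta\tilde J(L)$ lies in $h^nK/h^{n+1}K$. By the skein relation it is unchanged by crossing changes, so it depends only on the homotopy type of $L$. We first adjust $\tilde J$ on the homotopy types of the $L_\Lambda$, so that $\tilde J(L_\Lambda)=x_\Lambda$. Then we adjust it on the types with null-homotopic components, by induction on the number of such components, so that the last relation in \eqref{skein} holds.
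\end{proof}

\end{document}
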